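\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\Lb}{\mathfrak{b}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{mainthm}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

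\begin{document}

\title{The Deligne--Simpson problem with a regular unipotent class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Deligne--Simpson problem for every complex semisimple group when one conjugacy class is regular unipotent and the others are quasi-unipotent. The eigenvalues need not be generic. An irreducible solution exists exactly when certain dominant coweights attached to the classes satisfy a congruence and a strict dominance inequality. The main step shows that an irreducible solution can be replaced by one which has the same classes and a nilpotent Higgs field. As an application we obtain a criterion for unipotent classes which can be read off the Dynkin diagram.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple complex group and let $C_0,\dots,C_n$ be conjugacy classes in $G$, where $n\geq 2$. A \emph{solution} for these classes is a tuple of elements $g_i\in C_i$ with $g_0g_1\cdots g_n=1$. It is \emph{irreducible} if no proper parabolic subgroup contains all the $g_i$. The Deligne--Simpson problem asks when an irreducible solution exists. Simpson gave the following answer for $\mathrm{SL}_N$. Here $r(C)$ is the least rank of $g-c$, for $g\in C$ and $c\in\C$.

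\begin{thm*}[\cite{SimpsonProducts}]
Suppose that the classes $C_i\subset\mathrm{SL}_N(\C)$ have generic eigenvalues and that those of $C_0$ are distinct. An irreducible solution exists if and only if
$$\sum_{i=0}^n\dim C_i\geq 2N^2-2\qquad\text{and}\qquad\sum_{i=1}^n r(C_i)\geq N.$$
\end{thm*}

For matrices the theory was developed further by Katz \cite{Katz}, Kostov \cite{Kostov}, and Crawley-Boevey and Shaw \cite{CBS}. A complete answer is given in \cite{CBH}. These results rest on middle convolution and on quivers, which are not available for a general group. Work on other groups includes point counts for regular classes with generic eigenvalues \cite{KNWG}, an irregular version of the problem \cite{JakobYun}, and particular rigid triples \cite{DR,Yun,GM}.

Those rigid triples consist of \emph{quasi-unipotent} classes, which means that the semisimple parts have finite order, and one of their classes is regular unipotent. Such tuples describe the monodromy of families of varieties with a point of maximally unipotent monodromy. We solve the problem for all tuples of this kind and for all $G$. In particular we allow the eigenvalues to satisfy relations, so that reducible solutions may exist as well. To our knowledge no such criterion was known outside type $A$. Tuples without a regular unipotent class are not treated here.

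\subsection*{The main result}
Fix a maximal torus $T$ with cocharacter lattice $X_*$, simple roots $\Delta$ and root vectors $e_\alpha$. Let $\rho^\vee$ be the sum of the fundamental coweights. For $x\in\La=X_*\otimes\R$ put $\ee(x)=\exp(2\pi i x)\in T$. If $x$ is dominant, define
$$N_x=\sum_{\alpha\in\Delta,\ \alpha(x)=0}e_\alpha,\qquad g(x)=\ee(x)\exp(N_x).$$
We write $x\prec y$ if every coefficient of $y-x$ in the basis of simple coroots is strictly positive.

\begin{mainthm}
Let $C_0$ be the regular unipotent class and let $C_1,\dots,C_n$ be quasi-unipotent. An irreducible solution exists if and only if there are dominant $x_1,\dots,x_n\in\La$ and central elements $z_1,\dots,z_n\in G$ with
$$z_i\,g(x_i)\in\overline{C_i},\qquad z_1\cdots z_n=\ee(\rho^\vee)^{n-1},\qquad x_1+\dots+x_n\prec(n-1)\rho^\vee .$$
\end{mainthm}

The $x_i$ are confined to a bounded part of a lattice, so this is a finite test.

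The proof has two halves. Given the $x_i$, we write down a stable Higgs bundle whose underlying bundle reduces to $T$, and we deform its monodromy into the classes $C_i$. Constructing solutions from graded Higgs bundles is Simpson's method in \cite{SimpsonProducts}.

The converse is harder. The usual way to make a Higgs field nilpotent is to scale it to zero, but the limit may be reducible and its residues may lie in smaller orbits. We show that the nilpotent cone nevertheless contains a point at which neither happens. This combines the isotropy of the nilpotent cone, due to Laumon, Faltings and Ginzburg \cite{Laumon,Faltings,Ginzburg}, with the idea of decomposing a singular symplectic quotient into leaves, as in \cite{SL}. The coweights $x_i$ are then the vanishing orders of the nilpotent Higgs field.

\subsection*{An application}
For $J\subset\Delta$ put $u_J=\exp(\sum_{\alpha\in J}e_\alpha)$. This is a regular unipotent element of the Levi subgroup of type $J$.

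\begin{thm*}
Let $C_0$ be regular unipotent and let $C_1,\dots,C_n$ be unipotent. An irreducible solution exists if and only if there are subsets $J_i\subset\Delta$ with $u_{J_i}\in\overline{C_i}$, for $1\leq i\leq n$, and a cocharacter $\xi\in X_*$ with $\xi\succ0$ such that
$$\alpha(\xi)<\#\{i:\alpha\in J_i\}\qquad\text{for all }\alpha\in\Delta.$$
\end{thm*}

For example, in $E_8$ there is no irreducible solution for the regular class together with the classes $A_1$ and $D_5$, although the three dimensions add up to more than $2\dim G$.

\subsection*{Outline}
Section 2 fixes notation and collects what we use about Higgs bundles and their moduli. Theorem~\ref{main} is proved in Section 3. Section 4 treats unipotent classes and gives examples.

\section{Preliminaries and notation}

\subsection*{Coweights}
Let $B\supset T$ be the Borel subgroup of the positive roots, with Lie algebra $\Lb$ and nilradical $\Ln$. Let $P^\vee\supset X_*$ be the coweight lattice, with fundamental coweights $\omega_\alpha^\vee$. The map $\ee$ identifies $P^\vee/X_*$ with the centre of $G$. Since $2\rho^\vee\in X_*$, the element $\ee(\rho^\vee)$ is its own inverse. We identify $\Lg$ with its dual by the Killing form.

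For dominant $x$ the two factors of $g(x)$ commute and form its Jordan decomposition. An element of $\Ln$ is regular exactly when all its simple root components are nonzero. A regular nilpotent element lies in a unique Borel subalgebra and in no proper Levi subalgebra.

\subsection*{Irreducible tuples}
An irreducible tuple has finite centralizer and generates a group with reductive Zariski closure. Irreducibility is an open condition, because the varieties $G/P$ are complete. The following deformation argument is standard.

\begin{lemma}\label{deform}
Let $C_i'\subset\overline{C_i}$ be conjugacy classes. If there is an irreducible solution for $C_0',\dots,C_n'$, then there is one for $C_0,\dots,C_n$.
\end{lemma}

\begin{proof}
Let $(g_i')$ be an irreducible solution and consider the map
$$G^{n+1}\to G,\qquad (k_0,\dots,k_n)\mapsto\prod_i k_ig_i'k_i^{-1}.$$
Its differential at the identity has image $\sum_i\Ad(g_0'\cdots g_{i-1}')(1-\Ad g_i')\Lg$. A vector orthogonal to this space is fixed by $g_0'$, then by $g_1'$, and so on. It is therefore zero, and the map is a submersion at the identity.

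Choose $g_i\in C_i$ close to $g_i'$. By the implicit function theorem there are $k_i$ close to $1$ with $\prod_i k_ig_ik_i^{-1}=1$. This solution is close to $(g_i')$ and hence irreducible.
\end{proof}

\subsection*{Higgs bundles}
Fix a set $D_0=\{p_0,\dots,p_n\}$ of $n+1$ points of $\PP$. Solutions are homomorphisms $\pi_1(\PP\setminus D_0)\to G$ with local monodromy in $C_i$ at $p_i$.

Choose $m\geq4$ divisible by the orders of the semisimple parts of all the $C_i$. Let $\pi:Y\to\PP$ be the Galois cover with group $\Pi=H_1(\PP\setminus D_0,\Z/m)$. It has ramification index $m$ over each $p_i$ and is unramified elsewhere, and $Y$ has genus at least two. Let $D$ be the reduced preimage of $D_0$. Then
$$K_Y(D)=\pi^*K_{\PP}(D_0),\qquad \deg K_{\PP}(D_0)=n-1.$$
Pick $q_i\in Y$ over $p_i$. Let $\gamma_i$ be the generator of its stabilizer which acts on $T_{q_i}Y$ by $e^{2\pi i/m}$.

\begin{definition}
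A \emph{Higgs bundle} is a principal $G$-bundle $E$ on $Y$ together with a section $\theta$ of $\ad E\otimes K_Y(D)$.

Consider a reduction $E_P$ to a proper parabolic subgroup $P\supset B$ such that $\theta$ takes values in $\ad E_P$, and a nontrivial dominant character $\chi$ of $P$. Let $\cL_\chi$ be the associated line bundle. The Higgs bundle is \emph{stable} if $\deg\cL_\chi<0$ for all such $E_P$ and $\chi$, and \emph{semistable} if always $\deg\cL_\chi\leq0$. It is \emph{polystable} if it is stable or is induced from a stable Higgs bundle of degree zero for a proper Levi subgroup.
\end{definition}

Since regular nilpotent elements avoid proper Levi subalgebras,
\begin{equation}\label{polystable}
\text{a polystable Higgs bundle with a regular nilpotent residue is stable.}
\end{equation}

Suppose that $(E,\theta)$ is $\Pi$-equivariant. In a trivialization of $E_{q_i}$ the element $\gamma_i$ acts by some $s_i\in G$, and the residue of $\theta$ is some $N_i\in\Lg$ fixed by $s_i$. The pair $(s_i,N_i)$, taken up to conjugacy, is the \emph{local type} at $p_i$.

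We need the following case of the tame nonabelian Hodge correspondence. It is due to Simpson for $\mathrm{GL}_N$. For general $G$ see \cite{BGM}. We express rational parabolic weights through the action of $\Pi$.

\begin{thm}[\cite{SimpsonHarmonic,BGM}]\label{hodge}
The following two sets are in bijection.
\begin{enumerate}
\item Conjugacy classes of homomorphisms $\pi_1(\PP\setminus D_0)\to G$ whose image has reductive Zariski closure and whose local monodromies have unipotent $m$-th powers.
\item Isomorphism classes of $\Pi$-equivariant polystable Higgs bundles with nilpotent residues.
\end{enumerate}
If the local type at $p_i$ is $(s_i,N_i)$, then the local monodromy at $p_i$ is conjugate to $s_i\exp(N_i)$. The Higgs bundle is stable if and only if the restriction of the homomorphism to $\pi_1(Y\setminus D)$ is irreducible.
\end{thm}

\begin{rem}
With the opposite sign convention all local monodromies are inverted. This is harmless. Inverting a solution and reordering it by braid moves gives a solution for the inverse classes which generates the same group.
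\end{rem}

Equivariant $T$-bundles have an explicit description. By Hilbert's Theorem 90 such a bundle has an invariant rational section. It is therefore given by a finite sum $\sum_{p\in\PP}y_p\,p$, where $y_p\in\frac1mX_*$ for $p\in D_0$ and $y_p\in X_*$ otherwise. The line bundle of a character $\chi$ and the action of $\gamma_i$ on the fibre are
\begin{equation}\label{Tbundle}
\cL_\chi=\cO_Y\Big(\pi^*\sum_p\chi(y_p)\,p\Big),\qquad s_i=\ee(y_{p_i}).
\end{equation}

\subsection*{Moduli and framings}
Let $d_1,\dots,d_r$ be the degrees of the basic invariant polynomials on $\Lg$, and put $\cA=\bigoplus_jH^0(Y,K_Y(D)^{d_j})$. Evaluating these polynomials on $\theta$ defines the Hitchin map $h$ with values in $\cA$. It vanishes exactly when $\theta$ is nilpotent.

\begin{thm}[\cite{Faltings,Schmitt}]\label{moduli}
The stack of semistable Higgs bundles has a quasi-projective good moduli space $\cM$. The closed points of the stack are the polystable Higgs bundles, and the stable ones form an open set. The map $h:\cM\to\cA$ is proper.
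\end{thm}

A \emph{framing} of $E$ is a trivialization over $D$. Let $\cF$ be the stack of framed semistable Higgs bundles. The group $\Gamma=\prod_{q\in D}G$ acts on $\cF$ by changing the framing.

The objects of $\cF$ have no nontrivial automorphisms. Indeed, a faithful representation of $G$ gives a semistable Higgs vector bundle of degree zero, and the endomorphisms of such a bundle have constant rank. So an automorphism which is trivial at one point is trivial. Thus $\cF$ is an algebraic space, and it is a $\Gamma$-torsor over the stack in Theorem~\ref{moduli}. By Serre's criterion \cite[Proposition 3.3]{Alper} it is affine over $\cM$, and $\cM=\cF\git\Gamma$. The closed orbits are the polystable ones, and stable points have finite stabilizer.

Serre duality identifies $H^0(\ad E\otimes K_Y(D))$ with the dual of $H^1(\ad E(-D))$. Hence $\cF$ is an open substack, without automorphisms, of the cotangent stack of the stack of framed bundles. It is therefore smooth, and the Liouville form $\lambda$ gives a symplectic form $\Omega=d\lambda$. The action of $\Gamma$ is Hamiltonian. Its moment map $\mu$ is the tuple of residues, read in the framing. The components of $h$ Poisson commute; see \cite{Hitchin,Markman} and, for framed $G$-Higgs bundles, \cite{BLP}.

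\subsection*{Luna's theorems}
Let a reductive group $R$ act on a smooth variety $V$ with good quotient $V\git R$. The following statements are local on the quotient.

\begin{thm}[\cite{LunaSlices,LunaAdh}]\label{luna}
\leavevmode
\begin{enumerate}
\item The stabilizers of closed orbits are reductive and fall into finitely many conjugacy classes.
\item Suppose that $Rv$ is closed and that $v$ has stabilizer $S$. The differentials at $v$ of local functions on $V\git R$ are exactly the $S$-invariant linear forms on $T_vV/T_v(Rv)$.
\item Let $H\subset R$ be a finite subgroup and let $K$ be the identity component of its centralizer. Then $V^H\git K\to V\git R$ is finite. For $v\in V^H$ the orbit $Kv$ is closed if and only if $Rv$ is closed.
\end{enumerate}
\end{thm}

\section{The main result}

\begin{thm}\label{main}
Let $G$ be a connected semisimple complex group. Let $C_0$ be its regular unipotent class and let $C_1,\dots,C_n$ be quasi-unipotent classes. The following are equivalent.
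\begin{enumerate}
\item[(a)] There is an irreducible solution for $C_0,\dots,C_n$.
\item[(b)] There are dominant $x_1,\dots,x_n\in\La$ and central $z_1,\dots,z_n\in G$ with
$$z_i\,g(x_i)\in\overline{C_i},\qquad z_1\cdots z_n=\ee(\rho^\vee)^{n-1},\qquad x_1+\dots+x_n\prec(n-1)\rho^\vee .$$
\end{enumerate}
\end{thm}

Say that an equivariant Higgs bundle \emph{belongs to} the classes $C_i$ if its residues are nilpotent and its local types satisfy $s_i\exp(N_i)\in C_i$. The theorem follows from two propositions, in which the classes are as above.

\begin{prop}\label{propA}
If some stable equivariant Higgs bundle belongs to $C_0,\dots,C_n$, then so does one whose Higgs field is nilpotent.
\end{prop}

\begin{prop}\label{propB}
Condition {\rm(b)} holds if and only if there is a stable equivariant Higgs bundle with nilpotent Higgs field which belongs to $C_0,C_1',\dots,C_n'$ for some classes $C_i'\subset\overline{C_i}$.
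\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (a). Theorem~\ref{hodge} gives a polystable equivariant Higgs bundle which belongs to the $C_i$. Its residue at $q_0$ is regular nilpotent, so it is stable by \eqref{polystable}. Propositions~\ref{propA} and~\ref{propB} now give (b).

Assume (b). Proposition~\ref{propB} and Theorem~\ref{hodge} give a solution for $C_0,C_1',\dots,C_n'$. It is irreducible because its restriction to $\pi_1(Y\setminus D)$ is. Lemma~\ref{deform} gives (a).
\end{proof}

We begin with the more explicit of the two propositions.

\begin{proof}[Proof of Proposition~\ref{propB}]
Assume (b) and put $\xi=(n-1)\rho^\vee-\sum_i x_i\succ0$. Choose $\zeta_i\in P^\vee$ with $\ee(-\zeta_i)=z_i$. By the condition on $z_1\cdots z_n$ we may change $\zeta_1$ by an element of $X_*$ so that $\sum_i\zeta_i=(n-1)\rho^\vee$.

Put $y_i=x_i-\zeta_i$. Then $\ee(y_i)=z_i\ee(x_i)$ is the semisimple part of an element of $\overline{C_i}$, so $my_i\in X_*$. Let $E_T$ be the equivariant $T$-bundle of $\sum_{i=1}^n y_ip_i$ and let $E$ be the induced $G$-bundle. By \eqref{Tbundle},
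\begin{equation}\label{degree}
\deg\cL_\chi=-|\Pi|\,\chi(\xi).
\end{equation}

For $\alpha\in\Delta$ the divisor $\sum_{i=1}^n\alpha(\zeta_i)p_i$ has degree $n-1$. It is therefore the divisor of a rational section $\varphi_\alpha$ of $K_{\PP}(D_0)$. As a section of $\cL_\alpha\otimes K_Y(D)$, the pullback $\pi^*\varphi_\alpha$ has divisor $\pi^*\sum_i\alpha(x_i)p_i$, which is effective. Hence
$$\theta=\sum_{\alpha\in\Delta}\pi^*\varphi_\alpha\;e_\alpha$$
is an invariant nilpotent Higgs field on $E$. At $p_0$ we have $s_0=1$ and a regular residue. For $i\geq1$ the local type at $p_i$ is $(z_i\ee(x_i),N_{x_i})$. So $(E,\theta)$ belongs to $C_0$ and the classes of the elements $z_ig(x_i)$.

At the generic point of $Y$ the field $\theta$ is regular nilpotent. Every parabolic reduction which contains $\theta$ is therefore induced from $E_T$ through some $P\supset B$. Since $\xi\succ0$, formula \eqref{degree} shows that $(E,\theta)$ is stable.

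\smallskip
Conversely, let $(E,\theta)$ be as in the proposition. The residue at $q_0$ is regular, so $\theta$ is generically regular nilpotent. Hence there is a unique $B$-reduction $E_B$ for which $\theta$ takes values in $\Ln$. It is defined at the generic point, and it extends to $Y$ because $G/B$ is complete. By uniqueness it is $\Pi$-invariant.

Describe the induced $T$-bundle by $\sum_p y_p\,p$ as in \eqref{Tbundle}, and put $\xi=-\sum_p y_p$. Then \eqref{degree} holds, and stability gives $\xi\succ0$.

The simple root components of $\theta$ are nonzero invariant sections $\theta_\alpha$ of $\cL_\alpha\otimes K_Y(D)$. Thus $\theta_\alpha=\pi^*\varphi_\alpha$ for rational sections $\varphi_\alpha$ of $K_{\PP}(D_0)$. Define $\zeta_p\in P^\vee$ by $\alpha(\zeta_p)=\operatorname{ord}_p\varphi_\alpha$, and put $x_p=y_p+\zeta_p$. The divisor of $\theta_\alpha$ is $\pi^*\sum_p\alpha(x_p)p$, so every $x_p$ is dominant. Comparing degrees gives
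$$\sum_p\zeta_p=(n-1)\rho^\vee,\qquad\sum_px_p=(n-1)\rho^\vee-\xi .$$

For $1\leq i\leq n$ write $x_i=x_{p_i}$ and $z_i=\ee(-\zeta_{p_i})$. An element of finite order in $B$ is conjugate in $B$ to its image in $T$. So we can trivialize $E_B$ at $q_i$ in such a way that $s_i=\ee(y_{p_i})=z_i\ee(x_i)$. The residue $N_i$ lies in $\Ln$, and its $\alpha$-component is nonzero exactly when $\alpha(x_i)=0$.

The orbit of $N_i$ under $Z_G(s_i)^\circ$ is stable under $T$ and under nonzero scalars. As $t\to0$, the elements $t^{-2}\Ad\big((2\rho^\vee)(t)\big)N_i$ tend to a $T$-conjugate of $N_{x_i}$. It follows that $z_ig(x_i)\in\overline{C_i'}\subset\overline{C_i}$.

It remains to account for the points $p\notin\{p_1,\dots,p_n\}$. For these $y_p\in X_*$; at $p_0$ this holds because $s_0=1$. Let $\eta$ be the sum of the $x_p$ over these points. It is a dominant element of $P^\vee$, congruent modulo $X_*$ to the sum of the corresponding $\zeta_p$. Replace $x_1$ by $x_1+\eta$ and $z_1$ by $z_1\ee(-\eta)$. The product $z_1\ee(x_1)$ is unchanged, and $N_{x_1+\eta}$ lies in the closure of the $T$-orbit of $N_{x_1}$. So the first condition in (b) still holds. Now
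$$z_1\cdots z_n=\ee(-(n-1)\rho^\vee)=\ee(\rho^\vee)^{n-1},\qquad\sum_i x_i=(n-1)\rho^\vee-\xi,$$
which gives the other two conditions.
\end{proof}

Proposition~\ref{propA} needs two lemmas. The first is a framed form of the isotropy of the nilpotent cone, and its proof follows Ginzburg \cite{Ginzburg}.

\begin{lemma}\label{isotropic}
Let $W\subset\cF$ be a smooth irreducible locally closed subvariety on which $h=0$ and $\mu$ is constant. Then $\Omega|_W=0$.
\end{lemma}

\begin{proof}
Let $k$ be an algebraic closure of $\C(W)$. By Steinberg's theorem the universal bundle is trivial over the generic point of $Y_k$. There the nilpotent element $\theta$ lies in the nilradical of a rational Borel subalgebra, and this reduction extends to $Y_k$. So we may replace $W$ by a variety which is \'etale over a dense open subset, and assume that the whole family has a $B$-reduction $E_B$ for which $\theta$ takes values in $\Ln$. We may also assume that $E_B$ is trivialized along $D\times W$.

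This trivialization is a second framing. It defines a map $w\mapsto w'\in\cF$, and $w=\gamma(w)w'$ for a morphism $\gamma:W\to\Gamma$. Along the family $w'$ the deformations of the framed bundle come from $H^1(\ad E_B(-D))$. They pair to zero with $\theta$, because $\Lb$ is orthogonal to $\Ln$. Hence $\lambda$ pulls back to zero under $w\mapsto w'$.

Let $a$ be the value of $\mu$ on $W$. Then $\mu(w')=\Ad(\gamma)^{-1}a$, and therefore
$$\lambda|_W=\langle\mu(w'),\gamma^{-1}d\gamma\rangle=\langle a,d\gamma\,\gamma^{-1}\rangle .$$
Up to sign, the differential of this form is the pullback of the Kirillov--Kostant form under $w\mapsto\Ad(\gamma(w))^{-1}a$. That map takes values in the intersection of the orbit of $a$ with $\bigoplus_{q\in D}\Ln$. This intersection is isotropic by \cite[Theorem 3.3.7]{CG}.
\end{proof}

The second lemma produces a symplectic leaf through a closed orbit and bounds its dimension from below.

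\begin{lemma}\label{leaf}
Let a reductive group $K$ act on a smooth symplectic variety $F$, with moment map $\mu$ and good quotient $\kappa:F\to F\git K$. Let $v\in F$ have closed orbit and stabilizer $S$. Let $I\subset(\ker d\mu_v)^S$ be an isotropic subspace.

Then there is a holomorphic map $\Phi$ from a polydisc to $F$, obtained by applying to $v$ local Hamiltonian flows of $K$-invariant functions, such that $\kappa\circ\Phi$ has rank at least $2\dim d\kappa(I)$ at the origin.
\end{lemma}

\begin{proof}
Put $V=T_vF$ and $A=T_v(Kv)$, so that $\ker d\mu_v$ is the symplectic orthogonal $A^\perp$. Since $S$ is reductive, $V^S$ is a symplectic subspace. The space $H=(A^\perp)^S$ is the orthogonal of $A^S$ in $V^S$. Hence $H/(H\cap A)$ is symplectic.

By Theorem~\ref{luna}(2) the kernel of $d\kappa$ on $V^S$ is $A^S$. Thus $d\kappa$ identifies $H/(H\cap A)$ with $d\kappa(H)$. The image of $I$ in this symplectic space is isotropic, so
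$$\dim d\kappa(H)\geq2\dim d\kappa(I).$$
Again by Theorem~\ref{luna}(2), the values at $v$ of the Hamiltonian vector fields of local invariant functions fill out $H$. Choose such fields whose values form a basis of $H$, and let $\Phi$ be the composite of their flows applied to $v$. Then $d\Phi_0$ has image $H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propA}]
\emph{Step 1: the equivariant moduli space.}
The group $\Pi$ acts on $\cF$ by pullback and permutes the factors of $\Gamma$. So $\Gamma\rtimes\Pi$ acts on $\cF$, preserving $\Omega$, with good quotient $\cM/\Pi$.

Choose a framing of the given Higgs bundle, and let $v_0\in\cF$ be the resulting point. The equivariant structure, read in the framing, defines a homomorphic section $\sigma:\Pi\to\Gamma\rtimes\Pi$ whose image fixes $v_0$. Let $F\subset\cF$ be the fixed locus of $\sigma(\Pi)$. It is a smooth symplectic subvariety. Framed objects have no automorphisms, so each point of $F$ is an equivariant Higgs bundle. On its framed fibre at $q_i$ the element $\gamma_i$ acts by the same $s_i$ as for $v_0$.

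The identity component of the centralizer of $\sigma(\Pi)$ is $K\cong\prod_{i=0}^nZ_G(s_i)^\circ$. On $F$ the map $\mu$ takes values in the Lie algebra of $K$, and it is the moment map for $K$. Let $\kappa:F\to F\git K$ be the quotient. Theorems~\ref{moduli} and~\ref{luna}(3) show that $h:F\git K\to\cA$ is proper, and that the closed $K$-orbits in $F$ are the polystable ones.

\smallskip
\emph{Step 2: the locus with the prescribed classes.}
Let $O$ be the $K$-orbit of $\mu(v_0)$. It is a nilpotent orbit, and every point of $\mu^{-1}(O)\subset F$ belongs to $C_0,\dots,C_n$. At a stable point the stabilizer is finite, so $\mu$ is a submersion there. Hence the stable points of $\mu^{-1}(O)$ form a smooth open subset of $\mu^{-1}(\overline O)$. Let $U$ be its connected component through $v_0$. We must find a point of $U$ with $h=0$.

The closure $\overline U$ is an irreducible component of $\mu^{-1}(\overline O)$. By \eqref{polystable},
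\begin{equation}\label{closedorbit}
\text{if $v\in\overline U$ has closed orbit and $\mu(v)\in O$, then $v\in U$.}
\end{equation}
The orbits in $U$ are closed and have finite stabilizer, so each of them is a whole fibre of $\kappa$. The quotient $\kappa(U)$ is a symplectic orbifold by Marsden--Weinstein reduction. Let $2d$ be its dimension. It is open and dense in the irreducible variety $X=\kappa(\overline U)$. Its complement $\partial X=\kappa(\overline U\setminus U)$ is therefore empty or satisfies
\begin{equation}\label{boundary}
\dim\partial X<2d.
\end{equation}

\smallskip
\emph{Step 3: the nilpotent locus of $X$ has dimension at least $d$.}
We have $h(F)\subset\cA^\Pi$, and each linear form on $\cA^\Pi$ extends to a $\Pi$-invariant form on $\cA$. The Hamiltonian vector fields of the resulting functions on $\cF$ are tangent to $F$. So the components of $h$ Poisson commute on $F$, and hence on $\kappa(U)$. This gives $\dim h(X)\leq d$.

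Multiplication of $\theta$ by $t\in\C^*$ preserves $F$, the orbit $O$ and stability. It therefore preserves $U$. Thus $h(X)$ is stable under an action of $\C^*$ on $\cA$ with positive weights. It is closed because $h$ is proper, so it contains $0$. Let $Z$ be an irreducible component of $X\cap h^{-1}(0)$. Then
$$\dim Z\geq\dim X-\dim h(X)\geq d.$$

\smallskip
\emph{Step 4: $Z$ is not contained in $\partial X$.}
Over each point of $Z$ there is a closed orbit in $\overline U$. The stabilizers of these orbits fall into finitely many conjugacy classes. If $v\in\overline U$ has reductive stabilizer $S$, then $\mu(v)$ is a nilpotent element of the Lie algebra of the reductive group $Z_K(S)$. That group has finitely many nilpotent orbits. We can therefore find a subgroup $S$, an element $a$, and a smooth irreducible locally closed $W\subset\overline U$ with the following properties:
\begin{itemize}
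\item $\kappa$ maps $W$ dominantly to $Z$;
\item every $v\in W$ has closed orbit and stabilizer $S$, and satisfies $\mu(v)=a$.
\end{itemize}
If $a\in O$, then $W\subset U$ by \eqref{closedorbit}, and the proof is finished.

Suppose that $a\notin O$. Take a general point $v\in W$ and put $I=T_vW$. Then $I\subset(\ker d\mu_v)^S$ and $\dim d\kappa(I)=\dim Z\geq d$. By Lemma~\ref{isotropic} the space $I$ is isotropic. Let $\Phi$ be the map given by Lemma~\ref{leaf}.

The flow of an invariant function preserves $\mu$. It therefore preserves $\mu^{-1}(\overline O)$ and each of its irreducible components. So the image of $\Phi$ lies in $\overline U\cap\mu^{-1}(a)$, which is disjoint from $U$. Thus $\kappa\circ\Phi$ maps into $\partial X$ and has rank at least $2d$. This contradicts \eqref{boundary}.
\end{proof}

\section{An application}

If all classes are unipotent, the eigenvalues satisfy every possible relation. The criterion then takes the following form.

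\begin{thm}\label{unipotent}
Let $C_0$ be regular unipotent and let $C_1,\dots,C_n$ be unipotent. An irreducible solution exists if and only if there are subsets $J_i\subset\Delta$ with $u_{J_i}\in\overline{C_i}$, for $1\leq i\leq n$, and a cocharacter $\xi\in X_*$ with $\xi\succ0$ such that
$$\alpha(\xi)<\#\{i:\alpha\in J_i\}\qquad\text{for all }\alpha\in\Delta.$$
\end{thm}

\begin{proof}
In condition (b) of Theorem~\ref{main} we must have $z_i\ee(x_i)=1$. This says that $x_i\in P^\vee$ and $z_i=\ee(-x_i)$. Put $\xi=(n-1)\rho^\vee-\sum_ix_i$. The second and third conditions in (b) become $\xi\in X_*$ and $\xi\succ0$.

Given such $x_i$, let $J_i=\{\alpha\in\Delta:\alpha(x_i)=0\}$. Then $z_ig(x_i)=u_{J_i}$ and
$$\alpha(\xi)\leq n-1-\#\{i:\alpha\notin J_i\}=\#\{i:\alpha\in J_i\}-1.$$
Conversely, given the $J_i$ and $\xi$, put $x_i=\sum_{\alpha\notin J_i}\omega_\alpha^\vee$. The coweight $(n-1)\rho^\vee-\sum_ix_i-\xi$ is dominant. Adding it to $x_1$ gives data as in (b).
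\end{proof}

In the examples $n=2$, and the groups have trivial centre. So the question is whether there are dominant $x_1,x_2$ with $g(x_i)\in\overline{C_i}$ and $x_1+x_2\prec\rho^\vee$. Vectors are written in the basis of simple coroots, numbered as in Bourbaki. For the names, dimensions and closure order of unipotent classes see \cite{Carter}.

\begin{ex}
In $G_2$ we have $\omega_1^\vee=(2,3)$, $\omega_2^\vee=(1,2)$ and $\rho^\vee=(3,5)$. For each unipotent class $C$ there is a least dominant $x$ with $g(x)\in\overline C$:
$$\begin{array}{c|ccccc}
C&1&A_1&\tilde A_1&G_2(a_1)&G_2\\ \hline
x&(3,5)&(2,3)&(1,2)&(1,2)&(0,0)
\end{array}$$
Hence unipotent classes $C_1,C_2$ admit an irreducible solution in exactly two cases. Either both closures contain $\tilde A_1$, or one class is $A_1$ and the other is regular.
\end{ex}

\begin{ex}
In $E_8$ let $C_1$ be the class $A_1$ of root elements and let $C_2$ be unipotent. An irreducible solution exists if and only if $\overline{C_2}$ contains the class $A_4+A_3$.

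For sufficiency take $x_1=\rho^\vee-\omega_4^\vee$ and $x_2=\omega_5^\vee$. Then
$$\rho^\vee-x_1-x_2=\omega_4^\vee-\omega_5^\vee=(2,3,4,6,4,3,2,1)\succ0 .$$

For necessity, note that at most one simple root vanishes on $x_1$. Hence $x_2\prec\omega_j^\vee$ for some $j$. The last coordinates of $\omega_1^\vee,\dots,\omega_8^\vee$ are $2,3,4,6,5,4,3,2$, so that of $x_2$ is at most $5$. The simple roots which vanish on $x_2$ therefore form a system of one of the types
$$E_8,\ E_7,\ D_7,\ A_7,\ E_6+A_1,\ D_5+A_2,\ A_6+A_1,\ A_4+A_3,\ E_6,\ D_6,\ A_6,\ D_5+A_1 .$$
Each of the corresponding classes has $A_4+A_3$ in its closure.

The classes $D_5$ and $A_4+A_3$ both have dimension $200$. So there is no irreducible solution for $C_2=D_5$, although $240+58+200>2\dim E_8$.
\end{ex}

\begin{ex}
Theorem~\ref{main} also recovers the existence over $\C$ of the rigid triple in $E_8$ studied in \cite{Yun,GM}. Take $x_1=\frac12\rho^\vee$ and $x_2=\omega_1^\vee+\omega_4^\vee+\omega_6^\vee+\omega_8^\vee$. Then $g(x_1)$ is an involution with centralizer of type $D_8$, the element $g(x_2)$ is unipotent of class $4A_1$, and
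$$\rho^\vee-x_1-x_2=\tfrac12(2,4,5,7,6,4,3,1)\succ0 .$$
\end{ex}

\end{document}
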